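\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{vojta}{Vojta's inequality}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\covol{\operatorname{covol}}
\newcommand\SL{\operatorname{SL}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\A{\mathbb{A}}
\def\PP{\mathbb{P}}
\def\Maj{\mathfrak{M}}
\def\Nar{\mathfrak{N}}
\def\eps{\varepsilon}

\numberwithin{equation}{section}

\begin{document}

\title[Families of lattices and Waring's problem]{Short vectors in polynomial families of lattices, and Waring's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if one member of a polynomial family of lattices, indexed by the integer points of a box, has no short vector, then almost no member has a much shorter one. This gives a non-divergence estimate for unipotent orbits at polynomial times, in every degree and from every starting point. Our main application is to Waring's problem, and it depends on Vojta's inequality for rational points, a proof of which has recently been announced. Assuming that inequality, we show that Hypothesis K of Hardy and Littlewood holds once a sparse set of tuples is discarded. We deduce that $G(k) \leq 2k+1$ when $k$ is not a power of two, that $G(k) = 4k$ when $k \geq 4$ is a power of two, and that $k+1$ summands suffice for almost all integers satisfying the usual congruence conditions.
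\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Write $G(k)$ for the least $s$ such that every large integer is a sum of at most $s$ positive $k$th powers. It is expected that $G(k) \leq 4k$, but the known upper bounds have been of order $k \log k$ since Vinogradov's work in the 1930s. Wooley \cite{wooley} obtained $(1+o(1))k \log k$, and the sharpest general bound we know of is $G(k) \leq \lceil k(\log k + 4.20032) \rceil$, due to Br\"udern and Wooley \cite{brudern-wooley}.

Hardy and Littlewood \cite{hardy-littlewood} showed that a linear bound would follow from their Hypothesis K, which asserts that $n = x_1^k + \dots + x_k^k$ has $O(n^{\eps})$ solutions in positive integers. Mahler \cite{mahler} disproved this for $k = 3$ by means of the identity
\[ (9t^4)^3 + (3tu^3 - 9t^4)^3 + (u^4 - 9t^3u)^3 = u^{12}. \]
These solutions have a special feature. They have size about $N = u^4$, whereas differentiating in $t$ produces an integer vector of size only $O(N^{3/4})$ which is tangent to the surface $x_1^3 + x_2^3 + x_3^3 = u^{12}$.

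We will show that points with a short integer tangent vector are rare, and that they are the only obstruction to Hypothesis K. The first assertion is unconditional, and is a case of a general theorem about polynomial families of lattices. The second rests on the following statement, in which $h$ denotes a logarithmic Weil height and $\mu_E$ is a local Weil function for the divisor $E$ at the real place.

\begin{vojta}
Let $Y$ be a smooth irreducible projective variety over $\Q$ with canonical divisor $K_Y$. Let $E$ be a simple normal crossings divisor and $A$ an ample divisor on $Y$, and let $\eps > 0$. Then
\[ h_{K_Y}(P) + \mu_E(P) \leq \eps h_A(P) + O(1) \]
for all $P \in Y(\Q)$ outside a proper Zariski closed subset of $Y$.
\end{vojta}

This is Vojta's Main Conjecture \cite[Conjecture 3.4.3]{vojta-book} for the field $\Q$ and the single place $\infty$. It follows from the truncated form \cite[Conjecture 2.3]{vojta-abc}, since the truncated counting function is at most $h_E - \mu_E + O(1)$. A proof of the truncated form has recently been announced by OpenAI, and the announced statement is reproduced in \cite[Theorem 2.2]{jop}. We have not examined that proof, so we carry Vojta's inequality as an explicit hypothesis. \emph{Theorems \ref{waring} and \ref{hypk} are conditional on it, and on nothing else. Theorem \ref{nondiv} and Corollary \ref{orbits} are unconditional.}

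Let $R_s(n)$ be the number of ordered representations of $n$ as a sum of $s$ positive $k$th powers. The predicted value is
\[ M_s(n) := \frac{\Gamma(1+1/k)^s}{\Gamma(s/k)} \, \mathfrak{S}_s(n) \, n^{s/k-1}, \]
where $\mathfrak{S}_s(n)$ is the usual singular series.

\begin{theorem}\label{waring}
Assume Vojta's inequality, and let $k \geq 4$. The following hold with some $\delta = \delta(k,s) > 0$.
\begin{itemize}
\item[(i)] If $s \geq 2k+1$ then $R_s(n) \geq M_s(n) - O(n^{s/k-1-\delta})$.
\item[(ii)] If $s \geq k+1$ then $\sum_{n \leq X} |R_s(n) - M_s(n)| \ll X^{s/k-\delta}$.
\end{itemize}
In particular $G(k) \leq 2k+1$ if $k$ is not a power of two, and $G(k) = 4k$ if $k$ is a power of two.
\end{theorem}

Call $n$ \emph{admissible} if, modulo each prime power $p^j$, it is a sum of $k+1$ $k$th powers which are not all divisible by $p$. Part (ii) implies that all but $O(X^{1-\delta})$ of the admissible $n \leq X$ are sums of $k+1$ positive $k$th powers. By contrast, the sums of $k$ such powers have upper density at most $1/k!$.

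We deduce Theorem \ref{waring} in \S \ref{circle-sec} from the following substitute for Hypothesis K, which is proved in \S \ref{free-sec}.

\begin{theorem}\label{hypk}
Assume Vojta's inequality, and let $k \geq 2$ and $\eps > 0$. Then there is $\kappa > 0$ with the following property. For every $N$ one may delete $O(N^{k-\kappa})$ points from $\{1,\dots,N\}^k$ in such a way that $x_1^k + \dots + x_k^k$ takes each value $O(N^{\eps})$ times on the points that remain. In particular, $X^{1-o(1)}$ of the integers up to $X$ are sums of $k$ positive $k$th powers.
\end{theorem}

We come now to the theorem on lattices, which occupies \S\S \ref{poly-sec}--\ref{box-sec}. If $A$ is a real $a \times b$ matrix, write
\[ \lambda(A) := \inf \{ |Av| : v \in \Z^b, \ v \neq 0 \}. \]

\begin{theorem}\label{nondiv}
Let $a, b, d, m \geq 1$ be integers and let $H \geq 2$. Let $g$ be an $a \times b$ matrix of real polynomials in $m$ variables, of total degree at most $d$ and with coefficients bounded in absolute value by $H$. Let $B = \prod_{i=1}^m \{1,\dots,N_i\}$, where $N_i \leq H$, and suppose that $|g(n)v| \geq |v|/H$ for all $n \in B$ and $v \in \Z^b$. Put $\lambda_* := \max_{n \in B} \lambda(g(n))$. Then, for $1/H \leq \eps \leq 1/2$, the proportion of $n \in B$ with $\lambda(g(n)) < \eps \lambda_*$ is
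\[ \ll \log H \left( \exp\Big( - c \, \frac{\log^2(1/\eps)}{\log H} \Big) + \frac{1}{\min_i N_i} \right). \]
Here $c > 0$ and the implied constant depend only on $a, b, d, m$.
\end{theorem}

A term involving the shortest side is necessary. For example, if $g(n)$ is the column vector $(1/H, n_1 - 1)$ then $\lambda(g(n)) = 1/H$ on the whole face $n_1 = 1$.

\begin{corollary}\label{orbits}
Let $p : \Z \rightarrow \SL_b(\R)$ have polynomial entries, and let $\Lambda$ be any lattice in $\R^b$. If $1/N \leq \eps \leq 1/2$, then the number of positive integers $n \leq N$ for which $p(n)\Lambda$ has a non-zero vector of length less than $\eps$ is
\[ \ll N \log N \exp\Big( - c \, \frac{\log^2(1/\eps)}{\log N} \Big), \]
where $c > 0$ and the implied constant depend only on $p$ and $\Lambda$.
\end{corollary}

Thus for all but $o(N)$ values of $n \leq N$ the shortest vector of $p(n)\Lambda$ has length at least $\exp(-C\sqrt{\log N \log \log N})$.

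Here is how these results and their proofs relate to earlier work.

\begin{itemize}
\item Theorem \ref{nondiv} is a counterpart, for integer parameters, of the non-divergence estimate of Kleinbock and Margulis \cite{kleinbock-margulis}. Their estimate is for Lebesgue measure, and says nothing about the integers when $g(n+1)$ is far from $g(n)$. The question arises in connection with the conjectures of Shah \cite{shah} and Margulis on horocycle orbits at polynomial times. Katz \cite[\S 3]{katz} notes the lack of a non-divergence argument even along the squares; see \cite{kanigowski-radziwill} for recent work on these conjectures.

\item In \S \ref{box-sec} we pass from one parameter to several by covering a box with short progressions in many directions. This device is used for nilsequences by Green and Tao \cite[\S 3]{green-tao}, who also observe that a multiparameter statement must allow for a short side of the box.

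\item The proof of Proposition \ref{fibres} applies Vojta's inequality to many nearby points at once, and escapes the exceptional set because the tuples form a product. We take this idea from Jeong, Oh and Park \cite[Lemmas 2.3 and 2.4]{jop}, who use it on $\PP^1$ to count elliptic curves by conductor. It has antecedents in the fibre powers of Caporaso, Harris and Mazur \cite{chm} and in McKinnon's repulsion principle \cite{mckinnon}.

\item Discarding points whose tangent lattice is unbalanced is Peyre's notion of freeness \cite{peyre}, studied for hypersurfaces in exponentially many variables by Browning and Sawin \cite{browning-sawin}. Lemma \ref{tangent} is in the spirit of the links between height inequalities and small arithmetic derivatives in \cite[Chapter 6]{vojta-book} and \cite{pasten}.
\end{itemize}

\textsc{Notation.} We write $[N] = \{1,\dots,N\}$ and $e(\alpha) = e^{2\pi i \alpha}$. For a vector $v$, the quantity $|v|$ is the largest absolute value of a coordinate. Covolumes of lattices are Euclidean, and are taken inside their real span. In \S\S \ref{poly-sec}--\ref{box-sec} constants may depend on $a,b,d,m$, and thereafter on $k$, $s$ and the small parameters $\eps, \theta$.

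\section{Two lemmas on polynomials}\label{poly-sec}

The first lemma says that short vectors at many integer points of a line can be interpolated to give a short vector at the origin. What matters is that $H$ enters the conclusion only to a power $O(1/\ell)$, where $\ell$ is the number of points.

\begin{lemma}\label{interpolate}
Let $H, T \geq 2$ and $\eta \geq 1/H$. Let $g(t)$ be an $a \times b$ matrix of real polynomials in one variable, of degree at most $d$ and with coefficients bounded by $H$. Suppose that $t_1,\dots,t_{\ell} \in [-T,T]$ are distinct integers, and that $v_1,\dots,v_{\ell} \in \Z^b$ satisfy
\[ 0 < |v_i| \leq H, \qquad |g(t_i)v_i| \leq \eta. \]
Then $\lambda(g(0)) \leq H^{3ad/\ell} \, T^{O(\ell)} \eta$.
\end{lemma}

\begin{proof}
Put
\[ \phi(t) := \prod_{i=1}^{\ell} (t - t_i), \qquad \phi_i(t) := \frac{\phi(t)}{t - t_i}, \qquad r_i(t) := \frac{g(t) - g(t_i)}{t - t_i} \, v_i. \]
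Each $r_i$ is a polynomial of degree less than $d$ with values in $\R^a$. We identify it with its vector of coefficients in $\R^{ad}$, so that $|r_i| \leq A := bdH^2T^d$.

Let $K := \lceil (3\ell A H)^{ad/\ell} \rceil$. The $(K+1)^{\ell}$ sums $\sum_i c_i r_i$ with $c_i \in \{0,\dots,K\}$ lie in $[-\ell K A, \ell K A]^{ad}$. This cube is covered by
\[ \lceil 2\ell A/\eta \rceil^{ad} \leq (3 \ell A H)^{ad} < (K+1)^{\ell} \]
cubes of side $K\eta$. Subtracting two sums which lie in the same small cube, we find integers $c_1,\dots,c_{\ell}$, not all zero, such that $|c_i| \leq K$ and such that $r := \sum_i c_i r_i$ has $|r| \leq K\eta$.

Now consider
\[ w(t) := \sum_{i=1}^{\ell} c_i \phi_i(t) v_i \in \Z[t]^b. \]
This is not the zero polynomial, because $w(t_i) = c_i \phi_i(t_i) v_i$. From the definition of $r_i$ we have
\begin{equation}\label{identity} g(t) w(t) = \sum_{i=1}^{\ell} c_i \phi_i(t) \, g(t_i)v_i + \phi(t) r(t). \end{equation}
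For each of the polynomials $\phi, \phi_1,\dots,\phi_{\ell}$, the absolute values of the coefficients sum to at most $(1+T)^{\ell}$. Every coefficient of \eqref{identity} therefore has size at most $(\ell+1)(1+T)^{\ell} K \eta$.

Let $w_j t^j$ be the non-zero term of lowest degree in $w(t)$. The coefficient of $t^j$ in $g(t)w(t)$ is $g(0)w_j$, and $w_j$ is a non-zero integer vector. Hence
\[ \lambda(g(0)) \leq (\ell+1)(1+T)^{\ell} K \eta. \]
Finally $K \leq 2(3\ell bd T^d)^{ad/\ell} H^{3ad/\ell} \leq T^{O(1)} H^{3ad/\ell}$, since $T \geq 2$.
\end{proof}

The second lemma is a standard weak form of the Schwartz--Zippel lemma. It will be used in \S \ref{free-sec}.

\begin{lemma}\label{grid}
Let $A_1, A_2, \dots$ be finite subsets of $\Z$ of unbounded size. Then for each $m$ the union of the grids $A_j^m$ is Zariski dense in $\A^m$.
\end{lemma}

\begin{proof}
Suppose that a polynomial vanishes on all of the grids, and choose $j$ so that $|A_j|$ exceeds its degree. Expand the polynomial in powers of the last variable. Each coefficient must vanish on $A_j^{m-1}$, and so is zero by induction on $m$.
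\end{proof}

\section{Proof of Theorem \ref{nondiv}}\label{box-sec}

Throughout this section $g$, $B$, $H$ and $\lambda_*$ are as in Theorem \ref{nondiv}. We first prove a version with two free parameters.

\begin{proposition}\label{twoparam}
There is a constant $C \geq 1$ such that, for all integers $\ell \geq 1$ and $T$ with $2 \leq T \leq \min_i N_i$,
\[ \# \{ n \in B : \lambda(g(n)) < H^{-C/\ell} T^{-C\ell} \lambda_* \} \ll \frac{\ell}{T} |B|. \]
\end{proposition}

\begin{proof}
Set $\Theta := H^{C_1/\ell} T^{C_1 \ell}$, where $C_1$ is a large constant. For $j \geq 0$, say that $n \in B$ is \emph{$j$-good} if $\lambda(g(n)) \geq \Theta^{-j} \lambda_*$. We make the following claim.
\begin{itemize}
\item[($*$)] If $x \in B$ is $j$-good and $h \in \Z^m$ has $|h| \leq H$, then there are fewer than $\ell$ integers $t \in [-T,T]$ such that $x + th$ lies in $B$ and is not $(j+1)$-good.
\end{itemize}

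Suppose that $t_1,\dots,t_{\ell}$ were such integers, and put $\eta := \Theta^{-j-1}\lambda_*$. There are non-zero $v_i \in \Z^b$ with $|g(x + t_i h) v_i| < \eta$. Since $x + t_i h \in B$, the hypothesis of the theorem gives $1 \leq |v_i| \leq H\eta$. In particular $\eta \geq 1/H$. Also $\eta \leq \lambda_* \leq H^{O(1)}$, as one sees by applying $g$ to a standard basis vector. The coefficients of $t \mapsto g(x+th)$ are at most $H^{O(1)}$. We may therefore apply Lemma \ref{interpolate}, with $H^{O(1)}$ in place of $H$, to get
\[ \lambda(g(x)) \leq H^{O(1/\ell)} T^{O(\ell)} \eta < \Theta \eta \]
if $C_1$ is large enough. This contradicts the assumption that $x$ is $j$-good, and proves ($*$).

We use ($*$) first to pass from one point to most of a small cube. Choose $n_* \in B$ with $\lambda(g(n_*)) = \lambda_*$. Let $Q \subset B$ be a product of $m$ intervals, each of $T$ consecutive integers, with $n_* \in Q$. For $0 \leq j \leq m$ let $Q_j$ be the set of points of $Q$ which agree with $n_*$ in their last $m-j$ coordinates, and let $E_j$ be the set of points of $Q_j$ which are not $j$-good. Then $E_0$ is empty. The set $Q_j$ is a union of $T^{j-1}$ segments in the $j$th coordinate direction, one through each point of $Q_{j-1}$. Thus ($*$) gives $|E_j| \leq T |E_{j-1}| + \ell T^{j-1}$, and so
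\begin{equation}\label{smallcube} |E_m| \leq m \ell T^{m-1}. \end{equation}

Next we pass from $Q$ to $B$, using progressions which start in $Q$. Let $\mathcal{E}$ be the set of points of $B$ which are not $(m+1)$-good. For each $n \in \mathcal{E}$ and each integer $t \in (T/2, T]$, choose $x \in Q$ with $x \equiv n \pmod t$ and write $n = x + th$. This produces at least $T|\mathcal{E}|/2$ distinct triples $(x,h,t)$.

We have $|h_i| \leq 2N_i/T \leq H$, so the number of vectors $h$ which can occur is at most
\[ \prod_{i=1}^m (4N_i/T + 1) \leq 5^m |B|/T^m. \]
Fix one of them. A point $x \in E_m$ occurs with at most $T$ values of $t$. By ($*$), any other $x \in Q$ occurs with fewer than $\ell$ values. Using \eqref{smallcube}, we obtain
\[ \frac{T|\mathcal{E}|}{2} \leq \frac{5^m |B|}{T^m} \big( m\ell T^m + \ell T^m \big). \]
The proposition follows with $C = (m+1)C_1$.
\end{proof}

To obtain Theorem \ref{nondiv}, take
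\[ \ell := \Big\lceil \frac{2C \log H}{\log(1/\eps)} \Big\rceil, \qquad T_0 := \eps^{-1/(2C\ell)}, \qquad T := \min(\lfloor T_0 \rfloor, N_1,\dots,N_m). \]
Since $1/H \leq \eps \leq 1/2$, we have $\ell \leq 3C \log H/\log(1/\eps) \ll \log H$, and hence
\[ T_0 \geq \exp\Big( \frac{\log^2(1/\eps)}{6C^2 \log H} \Big). \]
Put $c := 1/(6C^2)$. If $T = 1$ then the claimed bound is $\gg 1$ and there is nothing to prove. Otherwise Proposition \ref{twoparam} applies. Each of $H^{C/\ell}$ and $T^{C\ell}$ is at most $\eps^{-1/2}$, so the proportion in question is $\ll \ell/T$. This is the required estimate.

\begin{proof}[Proof of Corollary \ref{orbits}]
Constants may now depend on $p$ and $\Lambda$. Write $\Lambda = A\Z^b$ and $g(n) := p(n)A$. Since $\det p(n) = 1$, both $g$ and $g^{-1}$ have polynomial entries. The hypotheses of Theorem \ref{nondiv} therefore hold on $B = [N]$, with $H$ a fixed power of $N$.

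We have $\lambda_* \geq \lambda(g(1)) > 0$. We may assume that $\eps^{1/2} \leq \min(\frac{1}{2}, \lambda(g(1)))$, because the corollary is trivial when $\eps \gg 1$. Then $\eps \leq \eps^{1/2}\lambda_*$, and we apply the theorem with $\eps^{1/2}$ in place of $\eps$. The term $1/N$ is absorbed by the exponential, since $\eps \geq 1/N$ and we may take $c \leq 1$.
\end{proof}

\section{Counting free points}\label{free-sec}

In this section we prove Theorem \ref{hypk}. Fix $k \geq 2$ and $0 < \theta < 1/2$, and write $F(x) := x_1^k + \dots + x_k^k$. Say that $x \in [N]^k$ is \emph{free} (at scale $N$) if there is no $v \in \Z^k$ with
\[ 0 < |v| \leq N^{1-\theta}, \qquad \nabla F(x) \cdot v = 0. \]
The integer vectors orthogonal to $\nabla F(x)$ form a lattice of rank $k-1$ and covolume $O(N^{k-1})$, which always contains a non-zero vector of size $O(N)$. Freeness says that it contains nothing much shorter.

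\begin{proposition}\label{mostfree}
There is $\kappa = \kappa(k,\theta) > 0$ such that all but $O(N^{k-\kappa})$ points of $[N]^k$ are free.
\end{proposition}

\begin{proof}
We may assume that $N$ is large. Define a $(k+1) \times k$ matrix $g(x)$ by
\[ g(x) v := \Big( \frac{v_1}{N}, \dots, \frac{v_k}{N}, \ \sum_{i=1}^k v_i x_i^{k-1} \Big). \]
The hypotheses of Theorem \ref{nondiv} hold with $B = [N]^k$ and $H = N$.

We claim that $\lambda(g(x_*)) \gg 1$ at the point $x_* := (N-1,\dots,N-k)$. The last coordinate of $g(x_*)v$ is an integer, so it suffices to consider non-zero $v$ for which it vanishes. In that case $N$ is a root of the polynomial
\[ q(t) := \sum_{i=1}^k v_i (t-i)^{k-1}. \]
If $q$ were identically zero we would have $\sum_i v_i i^j = 0$ for $0 \leq j < k$, which is impossible by Vandermonde's determinant. So $q$ has a lowest non-zero coefficient, and this coefficient is divisible by $N$. It is also $O(|v|)$. Hence $|v| \gg N$, which proves the claim.

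It follows that $\lambda_* \gg 1$. If $x$ is not free, then $\lambda(g(x)) \leq N^{-\theta} < N^{-\theta/2}\lambda_*$. By Theorem \ref{nondiv} with $\eps = N^{-\theta/2}$, the proportion of such $x$ is $\ll (N^{-c\theta^2/4} + N^{-1}) \log N$.
\end{proof}

To bound the number of free points on a level set of $F$, we need a form of Vojta's inequality which refers to tangent vectors. Let $W \subset \A^M$ be an irreducible variety over $\Q$ of dimension $D \geq 1$. If $P \in \Z^M$ is a smooth point of $W$, its \emph{tangent lattice} is
\[ L_P := T_P W \cap \Z^M. \]
This is a primitive sublattice of rank $D$. Choose a basis for it, and for $I \subset [M]$ with $|I| = D$ let $\Delta_I(P)$ be the $D \times D$ minor of the basis in the coordinates $I$. The integers $\Delta_I(P)$ have no common factor, and $\covol(L_P)^2 = \sum_I \Delta_I(P)^2$.

\begin{lemma}\label{tangent}
Assume Vojta's inequality. Let $W$ be as above and let $\eps > 0$. Then there is a proper closed subset $Z \subset W$, containing the singular locus, such that
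\[ |\Delta_I(P)| \ll_{W,\eps} (2+|P|)^{\eps} \prod_{i \in I} |P_i| \]
for all $I$ and all integer points $P = (P_1,\dots,P_M)$ of $W \setminus Z$.
\end{lemma}

The proof is a computation with heights, which we give in Appendix \ref{tangent-app}. This lemma is our only use of Vojta's inequality, and we need it only with $\eps = 1$.

\begin{proposition}\label{fibres}
Assume Vojta's inequality. For all $N$ and $n$, there are $O(N^{2k\theta})$ free points $x \in [N]^k$ with $F(x) = n$.
\end{proposition}

\begin{proof}
By a \emph{cluster} at scale $N$ we mean a set of free points of $[N]^k$ on which $F$ is constant, and in which $|x - x'| \leq N^{1-2\theta}$ for any two points $x, x'$. The box $[N]^k$ can be cut into $O(N^{2k\theta})$ pieces of this diameter. It is therefore enough to show that clusters have size $O(1)$.

Suppose on the contrary that there are clusters $S_j$, at scales $N_j$, with $|S_j| \rightarrow \infty$. Then $N_j \rightarrow \infty$. After permuting the coordinates, we may assume that the sets $A_j$ of first coordinates of points of $S_j$ have unbounded size. Fix an integer
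\begin{equation}\label{mlarge} m > (2k+1)/\theta, \end{equation}
put $M := k(m+1)$, and define
\[ \Sigma_j := \{ (x^{(0)}, x^{(1)} - x^{(0)}, \dots, x^{(m)} - x^{(0)}) : x^{(0)},\dots,x^{(m)} \in S_j \} \subset \Z^M. \]
We write points of $\A^M$ as $(y_0,\dots,y_m)$ with $y_i \in \A^k$.

The linear map which records the first coordinates of $y_0 + y_1, \dots, y_0 + y_m$ sends $\Sigma_j$ onto $A_j^m$. By Lemma \ref{grid}, the Zariski closure of $\Sigma := \bigcup_j \Sigma_j$ over $\Q$ dominates $\A^m$. It thus has an irreducible component $W$ of dimension $D \geq m$, and $\Sigma \cap W$ is dense in $W$.

Let $Z$ be the exceptional set given by Lemma \ref{tangent} for $W$, with $\eps = 1$. The set $\Sigma \cap (W \setminus Z)$ is infinite and each $\Sigma_j$ is finite. Hence there are points $P \in \Sigma_j \cap (W \setminus Z)$ with $N := N_j$ arbitrarily large. We will estimate $\covol(L_P)$ for such a point from above and from below. Constants may depend on $m$ and $W$, which are now fixed.

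The first $k$ coordinates of $P$ are at most $N$, and the others are at most $N^{1-2\theta}$ in absolute value. So Lemma \ref{tangent} gives
\begin{equation}\label{upper} \covol(L_P) \ll N^{1 + k + (1-2\theta)D}. \end{equation}

For the lower bound, note that the equations $F(y_0 + y_i) = F(y_0)$, for $1 \leq i \leq m$, hold on $\Sigma$ and hence on $W$. If $P$ comes from $x^{(0)},\dots,x^{(m)} \in S_j$, then every $(w_0,\dots,w_m) \in L_P$ therefore satisfies
\begin{equation}\label{tangency} \nabla F(x^{(i)}) \cdot (w_0 + w_i) = \nabla F(x^{(0)}) \cdot w_0 \qquad (1 \leq i \leq m). \end{equation}
Let $L'$ be the sublattice of $L_P$ on which $w_0 = 0$. It has rank at least $D - k > 0$. A non-zero element of $L'$ has $w_i \neq 0$ for some $i \geq 1$, and then $\nabla F(x^{(i)}) \cdot w_i = 0$ by \eqref{tangency}. Since $x^{(i)}$ is free, this forces $|w_i| > N^{1-\theta}$. Minkowski's first theorem now gives $\covol(L') \gg N^{(1-\theta)(D-k)}$.

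We have $\covol(L_P) = \covol(L')\covol(L_P/L')$, where the quotient carries the quotient Euclidean norm. The map $w \mapsto w_0$ embeds $L_P/L'$ in $\Z^k$ without increasing lengths, and every sublattice of $\Z^k$ has covolume at least $1$. Thus $\covol(L_P/L') \geq 1$, and
\begin{equation}\label{lower} \covol(L_P) \gg N^{(1-\theta)(D-k)}. \end{equation}

Comparing \eqref{upper} with \eqref{lower} and letting $N \rightarrow \infty$, we find that $\theta D \leq 2k+1$. Since $D \geq m$, this contradicts \eqref{mlarge}.
\end{proof}

Theorem \ref{hypk} follows from Propositions \ref{mostfree} and \ref{fibres}: choose $\theta \leq \eps/(2k)$, and delete the points which are not free. For its last assertion, observe that $F$ takes $\gg N^{k-\eps}$ distinct values on the remaining points, all of them at most $kN^k$.

\section{Proof of Theorem \ref{waring}}\label{circle-sec}

Let $k \geq 4$. Let $X$ be a large integer, put $N := \lfloor X^{1/k} \rfloor$, and write
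\[ f(\alpha) := \sum_{x \in [N]} e(\alpha x^k). \]
We use two systems of major arcs in $\R/\Z$, both centred at reduced fractions $a/q$. The wide arcs $\Maj$ are defined by
\[ q \leq \frac{N}{2k}, \qquad |\alpha - a/q| \leq \frac{N}{2kqX}, \]
and the narrow arcs $\Nar$ by
\[ q \leq N^{1/4}, \qquad |\alpha - a/q| \leq N^{1/4}/X. \]
A difference of two points of $\Nar$ lies within $2N^{1/4}/X$ of a fraction with denominator at most $N^{1/2}$. Hence, for large $X$,
\begin{equation}\label{arcs} \Nar \subset \Nar - \Nar \subset \Maj. \end{equation}

We need four classical facts, all of which may be found in \cite{vaughan}. First, Dirichlet's theorem and Weyl's inequality \cite[Lemma 2.4]{vaughan} give
\begin{equation}\label{weyl} \sup_{\alpha \notin \Nar} |f(\alpha)| \ll N^{1-\sigma}, \qquad \sigma := 2^{-k-2}. \end{equation}
Second, it follows from \cite[Theorem 4.1 and Lemma 4.9]{vaughan} that
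\begin{equation}\label{moment} \int_{\Maj} |f|^{k+1} \ll N^{1+\eps} \end{equation}
for every $\eps > 0$. Third, by \cite[Theorem 4.4]{vaughan}, if $s \geq k+1$ then there is $\delta_0 > 0$ such that
\begin{equation}\label{mainterm} \int_{\Maj} f(\alpha)^s e(-n\alpha) \, d\alpha = M_s(n) + O(N^{s-k-\delta_0}) \end{equation}
uniformly for $1 \leq n \leq X$. Fourth, by \cite[Theorems 4.5 and 4.6]{vaughan}, we have $\mathfrak{S}_s(n) \gg 1$ in each of the following cases: $s \geq 4k$; $s \geq 3k/2$ and $k$ is not a power of two; $s = k+1$ and $n$ is admissible.

Apply the results of \S \ref{free-sec} with $\theta := \sigma/(4k)$. Decompose
\[ f(\alpha)^k = U(\alpha) + V(\alpha), \]
where $U$ is the sum of $e(\alpha F(x))$ over the free points $x \in [N]^k$, and $V$ is the sum over the set $\mathcal{E}$ of the remaining points. Proposition \ref{mostfree} gives
\begin{equation}\label{vsup} \sup |V| \leq |\mathcal{E}| \ll N^{k-\kappa}, \end{equation}
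while Parseval's identity and Proposition \ref{fibres} give
\begin{equation}\label{umean} \int_0^1 |U|^2 \ll N^{k + \sigma/2}. \end{equation}

The bounds \eqref{weyl} and \eqref{umean} will dispose of the minor arcs. On $\Nar$ we must restore the deleted points. The saving $\kappa$ is too small for \eqref{vsup} alone to do this, so we also use the following estimate. Its proof is a duality argument of the kind familiar from restriction theory, as in \cite{bourgain}.

\begin{lemma}\label{restore}
We have
\[ \int_{\Nar} |V| |f|^{k+1} + \int_{\Nar} |V|^2 |f| \ll N^{k+1-\kappa/2}. \]
\end{lemma}

\begin{proof}
The bound for the first integral is immediate from \eqref{vsup} and \eqref{moment}. Call the second integral $J$. Then
\[ J = \sum_{x \in \mathcal{E}} \int_{\Nar} \overline{V(\alpha)} |f(\alpha)| e(\alpha F(x)) \, d\alpha. \]
Apply the Cauchy--Schwarz inequality, extend the sum to all $x \in [N]^k$, and expand the square. This gives
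\[ J^2 \leq |\mathcal{E}| \int_{\Nar} \int_{\Nar} |V(\alpha)V(\beta)| \, |f(\alpha)f(\beta)| \, |f(\alpha-\beta)|^k \, d\alpha \, d\beta. \]
Using $2|V(\alpha)V(\beta)| \leq |V(\alpha)|^2 + |V(\beta)|^2$ and symmetry, we obtain
\[ J^2 \leq |\mathcal{E}| \, J \sup_{\alpha \in \Nar} \int_{\Nar} |f(\beta)| |f(\alpha-\beta)|^k \, d\beta. \]
By H\"older's inequality and \eqref{arcs}, the last integral is at most $\int_{\Maj} |f|^{k+1}$. The result now follows from \eqref{vsup} and \eqref{moment}.
\end{proof}

We note one further estimate. If $u \geq k+2$ is an integer, then \eqref{weyl} and \eqref{moment} imply that
\begin{equation}\label{prune} \int_{\Maj \setminus \Nar} |f|^u \ll N^{u-k-\sigma/2}. \end{equation}
From now on put $\delta_1 := \min(\kappa/2, \sigma/2, \delta_0)$.

\begin{proof}[Proof of Theorem \ref{waring}(i)]
Let $s \geq 2k+1$ and take $X = n$. Counting only those representations in which the first two blocks of $k$ variables are free points, we have
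\[ R_s(n) \geq \int_0^1 U(\alpha)^2 f(\alpha)^{s-2k} e(-n\alpha) \, d\alpha. \]
By \eqref{weyl} and \eqref{umean}, the complement of $\Nar$ contributes $O(N^{s-k-\sigma/2})$. On $\Nar$ we use the inequality
\[ |U^2 f^{s-2k} - f^s| \leq N^{s-2k-1} \big( 2|V||f|^{k+1} + |V|^2|f| \big). \]
By Lemma \ref{restore}, replacing $U^2 f^{s-2k}$ by $f^s$ there costs $O(N^{s-k-\kappa/2})$. By \eqref{prune} we may then enlarge $\Nar$ to $\Maj$, and \eqref{mainterm} gives
\[ R_s(n) \geq M_s(n) - O(N^{s-k-\delta_1}). \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{waring}(ii)]
Let $s \geq k+1$. Write $R'(n)$ and $R''(n)$ for the $n$th Fourier coefficients of $Uf^{s-k}$ and $f^s 1_{\Maj}$ respectively. For $n \leq X$, the difference $R_s(n) - R'(n)$ counts the representations whose first $k$ variables form a point of $\mathcal{E}$. Thus
\[ \sum_{n \leq X} |R_s(n) - R'(n)| \leq |\mathcal{E}| N^{s-k} \ll N^{s-\kappa}. \]
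By \eqref{mainterm} we also have $\sum_{n \leq X} |R''(n) - M_s(n)| \ll N^{s-\delta_0}$. Finally, by Parseval's identity,
\begin{align*}
\sum_n |R'(n) - R''(n)|^2 \ll \int_{\Nar} |V|^2 |f|^{2s-2k} &+ \int_{(\R/\Z) \setminus \Nar} |U|^2 |f|^{2s-2k} \\ &+ \int_{\Maj \setminus \Nar} |f|^{2s}.
\end{align*}
Each of the three integrals is $O(N^{2s-k-\delta_1})$: the first by Lemma \ref{restore}, the second by \eqref{weyl} and \eqref{umean}, and the third by \eqref{prune}. The Cauchy--Schwarz inequality now gives $\sum_{n \leq X} |R'(n) - R''(n)| \ll N^{s-\delta_1/2}$, and (ii) follows.
\end{proof}

The upper bounds for $G(k)$ follow from (i) and the lower bounds for the singular series quoted above. The matching inequality $G(k) \geq 4k$, for $k \geq 4$ a power of two, is classical \cite[Chapter XXI]{hardy-wright}. This completes the proof of Theorem \ref{waring}.

For the statement about admissible integers, note that each admissible $n \in (X/2, X]$ with $R_{k+1}(n) = 0$ contributes $\gg X^{1/k}$ to the sum in (ii). There are therefore $O(X^{1-\delta})$ of them, and one sums over dyadic ranges.

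\section{Limitations}

We record two things which the argument does not give.

\begin{itemize}
\item Theorem \ref{waring}(i) is a lower bound, not an asymptotic formula. The points which are not free are few in total, but we have not shown that they make a small contribution to every individual $R_s(n)$.
\item Corollary \ref{orbits} does not rule out escape of mass along $p(n)\Lambda$. That would require a non-trivial bound for fixed $\eps$, whereas the two factors $H^{O(1/\ell)}$ and $T^{O(\ell)}$ in Lemma \ref{interpolate} cannot both remain bounded as $H \rightarrow \infty$.
\end{itemize}

\appendix

\section{A lemma about tangent lattices}\label{tangent-app}

Here we prove Lemma \ref{tangent}. Let $z_1,\dots,z_M$ be the coordinate functions on $W$. For $J \subset [M]$ with $|J| = D$, put $\omega_J := \bigwedge_{j \in J} dz_j$. At a smooth integer point $P$, the value of $\omega_J$ on the chosen basis of $L_P$ is $\Delta_J(P)$.

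There are finitely many sets $I$, so we may treat them one at a time. If $\omega_I$ vanishes identically then $\Delta_I(P) = 0$ at every smooth point, and there is nothing to prove. Assume that it does not. In particular, the functions $z_i$ with $i \in I$ are non-constant.

Let $\overline{W}$ be the closure of $W$ in $(\PP^1)^M$. By Hironaka's theorem there is a birational morphism $\pi : Y \rightarrow \overline{W}$ over $\Q$, with $Y$ smooth and projective, such that the zeros and poles on $Y$ of the $z_i$, $i \in I$, are contained in a simple normal crossings divisor $E$. Embed $Y$ in a projective space and let $A$ be a hyperplane section.

Choose a dense open subset $W^{\circ} \subset W$ over which $\pi$ is an isomorphism, which is disjoint from $\pi(E)$, and on which $\omega_I$ has no zero. Shrinking it if necessary, we may assume that $\pi^{-1}$ is given on $W^{\circ}$ by one tuple of integer polynomials with no common zero. We regard $W^{\circ}$ as a subset of $Y$. For integer points $P \in W^{\circ}$ we then have
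\begin{equation}\label{ample} h_A(P) \ll \log(2 + |P|). \end{equation}
Moreover $\Delta_I(P) \neq 0$ and, since the top forms at $P$ make up a one-dimensional space,
\begin{equation}\label{ratio} \omega_J(P) = \frac{\Delta_J(P)}{\Delta_I(P)} \, \omega_I(P) \qquad \text{for all } J. \end{equation}

Choose $q \geq 1$ such that $Y$ extends to a smooth projective scheme $\mathcal{Y}$ over $\Z[1/q]$, and $\pi$ extends to a morphism $\mathcal{Y} \rightarrow (\PP^1)^M$. For $p \nmid q$, give the canonical bundle of $Y$ the $p$-adic metric induced by the relative canonical bundle of $\mathcal{Y}$. At the other places of $\Q$ choose any continuous metric. Then
\begin{equation}\label{height} h_{K_Y}(P) = - \log \Vert \omega_I(P) \Vert_{\infty} - \sum_p \log \Vert \omega_I(P) \Vert_p + O(1). \end{equation}

Consider first a prime $p$. The integer point $P$ lies in the compact subset of $Y(\Q_p)$ on which $|z_j|_p \leq 1$ for all $j$, and each $\omega_J$ is regular there. Hence $\Vert \omega_J(P) \Vert_p \leq C_p$ for all $J$, with $C_p$ independent of $P$. If $p \nmid q$ we may take $C_p = 1$. Indeed, $P$ then extends to a $\Z_p$-point of the open subscheme of $\mathcal{Y}$ lying over $\A^M$, and on this subscheme $\omega_J$ is a regular section of the relative canonical bundle.

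Because the $\Delta_J(P)$ have no common factor, one of them is prime to $p$. Using this $J$ in \eqref{ratio}, we get $\Vert \omega_I(P) \Vert_p \leq C_p |\Delta_I(P)|_p$. By the product formula,
\begin{equation}\label{finite} - \sum_p \log \Vert \omega_I(P) \Vert_p \geq \log |\Delta_I(P)| - O(1). \end{equation}

Now consider the real place. Each $dz_i/z_i$ with $i \in I$ is a global section of $\Omega^1_Y(\log E)$. Their wedge product $\omega_I/\prod_{i \in I} z_i$ is therefore a global section of $\mathcal{O}_Y(K_Y + E)$, and as such has bounded norm on the compact set $Y(\R)$. In other words,
\begin{equation}\label{real} \log \Vert \omega_I(P) \Vert_{\infty} \leq \sum_{i \in I} \log |P_i| + \mu_E(P) + O(1). \end{equation}

Combining \eqref{height}, \eqref{finite} and \eqref{real}, we obtain
\[ \log |\Delta_I(P)| - \sum_{i \in I} \log |P_i| \leq h_{K_Y}(P) + \mu_E(P) + O(1). \]
For any $\eps' > 0$, Vojta's inequality bounds the right-hand side by $\eps' h_A(P) + O(1)$, outside a proper closed subset of $Y$. By \eqref{ample} this is at most $\eps \log(2+|P|) + O(1)$ if $\eps'$ is small enough. The lemma follows, with $Z$ containing $W \setminus W^{\circ}$ and the image in $W$ of the exceptional subset. \qed

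\end{document}
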